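\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumitem}
\allowdisplaybreaks

\let\pa\partial
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Implosions in one space dimension]{Construction of implosions for the one-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Implosions in gas dynamics are usually attributed to the geometric focusing of waves in two or three space dimensions. We prove that they also occur in one dimension. For an ideal polytropic gas whose adiabatic exponent is sufficiently close to one, we construct an entropy solution to the full Euler equations whose density, pressure, temperature, and velocity become infinite at one point in finite time. The initial data are Lipschitz continuous and constant near $\pm\infty$, they have constant entropy, and the density stays bounded away from zero. Before the blow-up time, the solution is piecewise Lipschitz continuous with finitely many Lax shocks and contact discontinuities. The singularity results from a cascade in which compression waves generate shocks, and the hot layers behind these shocks amplify the compression waves that generate the next shocks.
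\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Compressible flows typically lose their smoothness through shocks, at which the gradient becomes infinite while the flow stays bounded. An implosion is a stronger singularity, at which the density, the pressure, or the velocity becomes infinite. Implosions are well known in two and three space dimensions, where converging waves are amplified by geometric focusing \cite{Gud42,JeTs20,MRRS22}. This effect is absent for planar waves. In this paper, we show that a planar flow of an ideal gas can implode nevertheless, starting from Lipschitz data and without coming close to vacuum.

We study the Euler equations in Lagrangian coordinates,
\begin{align}\label{euler}
  v_t-u_x=0, \quad u_t+p_x=0, \quad
  \Big(e+\frac{u^2}{2}\Big)_t+(pu)_x=0, \quad x\in\R,
\end{align}
where $v=1/\rho$ is the specific volume, $u$ is the velocity, $p$ is the pressure, and $e=pv/(\gamma-1)$ is the internal energy, which is proportional to the temperature. The adiabatic exponent satisfies $\gamma>1$.

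Several results exclude an implosion under additional hypotheses. Bounded global solutions exist for data of small variation \cite{Gli65} and, for data in a fixed compact set of states, if the product of $\gamma-1$ and the variation is small \cite{Liu77,Tem81}. The isentropic system has bounded invariant regions \cite{CCS77}. Classical solutions to \eqref{euler} are bounded in terms of the size of the data and the variation of the initial entropy \cite{CYZ13}. None of these results covers general large solutions with shocks, which produce new entropy variation. It is a long-standing question whether large $BV$ solutions to a physical system of conservation laws can break down in finite time, even in the weaker sense that the total variation becomes infinite; see \cite[Sec.~4]{Bre23} and \cite{BCZ18}. We prove that the amplitude itself can become infinite.

We call $(v,u,p)$ a {\em piecewise Lipschitz entropy solution} on $[0,T)$ if the following holds on every strip $\R\times[0,T']$ with $T'<T$. The functions $\log v$, $u$, $\log p$ are bounded and have uniformly bounded variation in $x$. Away from finitely many points, they are locally Lipschitz continuous up to either side of finitely many curves, and they solve \eqref{euler} a.e. Each curve is a contact discontinuity or a shock satisfying the Rankine--Hugoniot and Lax conditions. Such a triple is a weak solution, and it satisfies the physical entropy inequality.

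\begin{theorem}[Planar implosion]\label{thm.main}
There exists $\gamma_0>1$ with the following property. For every $1<\gamma<\gamma_0$, there are $T>0$, $x_*\in\R$, and a piecewise Lipschitz entropy solution to \eqref{euler} on $[0,T)$ such that:
\begin{enumerate}[label=\rm(\roman*)]
\item The initial data are Lipschitz continuous and constant near $-\infty$ and near $+\infty$, and $pv^\gamma$ is initially constant.
\item The functions $\rho$ and $e$ have positive lower bounds on $\R\times[0,T)$, and $(\rho,u,p)$ is bounded outside every neighborhood of $(x_*,T)$.
\item There are $c,\beta>0$ such that, for all $t$ close to $T$,
\begin{align*}
  \|f(\cdot,t)\|_{L^\infty(\R)}\ge c(T-t)^{-\beta}
  \quad\mbox{for each }f\in\{\rho,u,p,e\}.
\end{align*}
\end{enumerate}
\end{theorem}

By \cite{Wag87}, the solution is also an entropy solution in Eulerian coordinates. The restriction on $\gamma$ is needed in our proof, and we obtain no information on exponents such as $7/5$ or $5/3$.

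The idea is to let the flow build its own amplifier. Set $\mu=(\gamma-1)/(\gamma+1)$, and measure the strength of a compression wave, roughly, by $\sqrt\mu$ times the increase of $\log p$. For small $\mu$, we prove three facts:
\begin{itemize}
\item A focusing compression wave of strength at most $0.53$ crosses a strong shock of the opposite family with almost unchanged strength (Proposition \ref{prop.shock}).
\item When the wave passes from the hot gas behind the shock into a gas whose sound speed is smaller by a factor $r$, its strength is multiplied by $2r/(r+1)$ (Proposition \ref{prop.contact}).
\item A train of shocks that hardly heats the gas can merge into one strong shock without a reflected wave. This leaves hot gas next to cold gas (Lemma \ref{lem.merge}).
\end{itemize}
Suppose that a wave of strength close to $0.53$ has entered the hot gas behind a very strong shock. The sound speed there is large, so the wave carries a large velocity. A part of strength less than $0.51$ suffices to launch eleven trains into the adjacent cold gas. The last train reproduces the very strong shock, now facing in the opposite direction. The first ten trains create weaker shocks ahead of it, whose hot layers amplify a wave of strength about $0.01$, arriving from the other side, to the strength needed for the next round. The process is repeated on ever smaller scales, and the pressure and the temperature grow by a fixed factor in each round.

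The compression waves have to focus with increasing precision. We therefore prescribe them where they are needed and trace them back to the initial time, using $x$ as the evolution variable. Lax's Riccati equation \cite{Lax64} shows that a compression wave does not break in this direction. The exchange of $x$ and $t$ is a standard device in boundary controllability \cite{Li10}. That layers of light and heavy material can concentrate the energy of a planar wave was observed by Zababakhin \cite{Zab66}, who considered infinitely many layers prepared in advance. Here, the layers are produced by the flow.

Theorem \ref{thm.main} should be compared with three groups of one-dimensional examples. First, Jenssen \cite{Jen00} and Baiti and Jenssen \cite{BaJe01} obtained blow-up of the amplitude from infinitely many interactions in finite time. These are the closest earlier results, but they concern specially designed $3\times3$ systems without a strictly convex entropy. Second, blow-up of the variation for the $p$-system was shown for approximate solutions in \cite{BCZ18} and for bounded solutions obtained by convex integration in \cite{Kru24}. Third, explicit collapsing Euler flows are known, whose data are unbounded or reach vacuum; see \cite{Jen26,LRBB26} for recent work.

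Section \ref{sec.prep} collects the equations along characteristics. We transport focusing waves across shocks and contacts in Section \ref{sec.focus} and construct the merging trains in Section \ref{sec.merge}. These pieces are assembled inside the backward cone of the singular point in Section \ref{sec.cone}. The flow is extended to the whole line in Section \ref{sec.out}, and Section \ref{sec.proof} completes the proof.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}\label{sec.prep}

\subsection{Characteristic variables}

We set
\begin{align*}
  \eps=\frac{\gamma-1}{2\gamma}, \quad \mu=\frac{\gamma-1}{\gamma+1}, \quad
  k=\sqrt{\frac{pv}{\gamma}}, \quad a=kp^{-\eps}, \quad Z=\frac pk,
\end{align*}
so that $(1-\eps)(1+\mu)=1$ and $\eps(1+\mu)=\mu$. The sound speed is $\gamma k$, the Lagrangian sound speed is $Z$, and $a$ is an increasing function of the entropy. Away from discontinuities, \eqref{euler} is equivalent to
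\begin{align}\label{smooth}
  u_t+p_x=0, \quad p_t+Z^2u_x=0, \quad a=a(x).
\end{align}
The $(\pm)$-characteristics are the integral curves of $\D_\pm=\pa_t\pm Z\pa_x$. We define
\begin{align*}
  w=u+\frac k\eps, \quad z=u-\frac k\eps, \quad
  X_+=\frac{1-\eps}{2k}w_t, \quad X_-=-\frac{1-\eps}{2k}z_t.
\end{align*}
Then $X_++X_-=(\log Z)_t$ and $X_+-X_-=(1-\eps)u_t/k$. A wave is compressive if the corresponding $X_\pm$ is positive. By \eqref{smooth}, the time derivatives along a curve with speed $\nu Z$ are
\begin{equation}\label{tang}
\begin{aligned}
  \frac{\dd\log p}{\dd t}&=(1+\mu)\big((1-\nu)X_++(1+\nu)X_-\big), \\
  \frac{\dd u}{\dd t}&=(1+\mu)k\big((1-\nu)X_+-(1+\nu)X_-\big).
\end{aligned}
\end{equation}
The next lemma is a form of the Riccati equations in \cite{CYZ13,Lax64}.

\begin{lemma}[Riccati equations]
Solutions to \eqref{smooth} satisfy
\begin{align}\label{ricc}
  \D_\pm X_\pm=X_\pm\big(X_\pm+(1-2\mu)X_\mp\big)
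  +\tfrac12(X_\mp-X_\pm)\D_\pm\log a.
\end{align}
If $a$ is constant, then $\D_+w=\D_-z=0$, the sign of $X_\pm$ is preserved along $(\pm)$-characteristics, and
\begin{align}\label{lax}
  \D_\pm\frac{Z^\kappa}{X_\pm}=-Z^\kappa\quad\mbox{where }X_\pm\neq0,
  \qquad\kappa=\tfrac12-\mu.
\end{align}
\end{lemma}

\begin{proof}
Equations \eqref{smooth} give $\D_+w=\eps^{-1}pa'/a$. We differentiate in $t$ and eliminate $w_x$:
\begin{align*}
  \D_+w_t=(\log Z)_tw_t+k(\log p)_t\D_+\log a.
\end{align*}
By \eqref{tang} with $\nu=1$, we have $\D_+\log k=2\mu X_-+\D_+\log a$ and $\D_+\log Z=2X_--\D_+\log a$. This yields both formulas for the upper sign. The lower sign follows from the reflection $(x,u)\mapsto(-x,-u)$.
\end{proof}

\subsection{Jumps and symmetries}

Consider a shock moving to the right. We write $f$ for the front state, $b$ for the back state, and $q=p_b/p_f>1$. The Rankine--Hugoniot conditions \cite{CoFr48} and the shock speed $\sigma$ are
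\begin{equation}\label{rh}
\begin{aligned}
  & u_b=u_f+k_f\varphi(q), \quad k_b=k_f\psi(q), \quad
  \sigma=\frac{p_b-p_f}{u_b-u_f}, \quad\mbox{where} \\
  & \varphi(q)=(q-1)\sqrt{\frac{1+\mu}{q+\mu}}, \quad
  \psi(q)=\sqrt{\frac{q(\mu q+1)}{q+\mu}}.
\end{aligned}
\end{equation}
The Lax inequalities $Z_f<\sigma<Z_b$ hold for all $q>1$. All our shocks have $q=m^2/\mu$ with $m$ in a fixed compact subset of $(0,\infty)$. In this case, as $\mu\to0$,
\begin{align}\label{strong}
  \sqrt\mu\,\varphi\to m, \quad \psi\to\sqrt{1+m^2}, \quad
  \frac{q\varphi'}{\varphi}\to\frac12, \quad \frac{\sigma}{Z_b}\to0.
\end{align}
A contact is a vertical line across which $u$ and $p$ are continuous. If $a^{\rm right}=ra^{\rm left}$, then
\begin{align}\label{trans}
  X_\pm^{\rm right}=\frac{r+1}{2r}X_\pm^{\rm left}+\frac{r-1}{2r}X_\mp^{\rm left}.
\end{align}

The {\em symmetries} of \eqref{euler} that we use are the reflection, the translations of $x$, $t$, $u$, and the scalings
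\begin{align*}
  (x,t,u,p,k)\mapsto(\bar t\bar p\bar k^{-1}x,\ \bar tt,\ \bar ku,\ \bar pp,\ \bar kk),
  \quad \bar t,\bar p,\bar k>0.
\end{align*}
We call $\bar t$, $\bar p$, $\bar k$ the units of time, pressure, and velocity.

\subsection{Local theory and conventions}

We rely on two classical results \cite{LiYu85}.
\begin{enumerate}[label=(L\arabic*)]
\item Let $a$ be constant. Prescribe $w$ on a curve transversal to the $(+)$-characteristics and $z$ on a curve transversal to the $(-)$-characteristics, as in the Cauchy, Goursat, or mixed problem. Then a unique solution exists in the domain of determinacy, as long as $|\log k|$ and $|X_\pm|$ stay bounded.
\item A solution to \eqref{euler} with finitely many separated shocks and contacts has a unique continuation forward in time, as long as the discontinuities do not meet, the shocks do not degenerate, and $|\log p|$, $|\log k|$, $|X_\pm|$ stay bounded.
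\end{enumerate}
The existence times depend on the derivatives of the data only through their suprema, so both results extend from $C^1$ data to Lipschitz data by approximation. The same applies to the estimates derived from \eqref{ricc} and \eqref{lax}. A bound for $X_\pm$ on a curve is understood as a bound for the corresponding tangential derivatives in \eqref{tang}.

In (L1), we also solve to the right of a vertical line whose data have finitely many jumps at which {\em both $w$ and $z$ decrease}. For this, we replace each jump by a steep linear ramp, on which $X_+<0<X_-$. By \eqref{lax}, along the characteristics attached to the ramp, $|X_\pm|$ is bounded by a multiple of the inverse distance to the line, uniformly in the steepness. In the limit, a centered compression wave arrives at the jump point, and a centered rarefaction wave leaves it. Formula \eqref{lax} remains valid with $1/X_\pm=0$ at this point.

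The construction involves parameters $n$, $\mu$, $K$, $\eta$, $\delta$, which are fixed in this order, and a small number $\omega$. The constants $C,c>0$ and those in $O(\cdot)$ may depend on $n$, $\mu$, $K$, but not on $\omega$, $\eta$, $\delta$ or on the indices $j$, $N$ introduced later. We write $o(1)$ for a quantity that becomes arbitrarily small if $\mu$ is small and then $\omega$, $\eta$, $\delta/\eta$ are small depending on $\mu$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Transport of focusing waves}\label{sec.focus}

Let $T$ be given and set $\theta=T-t$. The quantities $\theta X_\pm$ are invariant under scaling. A left-moving compression wave that is centered at time $T$ satisfies $\theta X_-=1$ and $X_+=0$. We say that a vertical segment $J\subset\{t<T\}$, with Lipschitz data $(u,p)$ and a constant value of $a$, is {\em $\omega$-focusing} if
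\begin{align*}
  |\theta X_--1|+|\theta X_+|\le\omega\quad\mbox{on }J.
\end{align*}
Its {\em strength} is $\lambda=\sqrt\mu\,|\Delta z|/(2k)$, where $\Delta z$ is the increment along $J$ and $k$ is evaluated at the lower end.

We call $J$ {\em normalized} if it lies on $x=1$ and if $\theta=1$, $(u,p,k)=(0,1,1)$ at its lower end. This can be achieved by a symmetry. If $J$ is normalized, $\lambda\le1$, and $\omega\le\frac12$, then $k\ge1$ and $-\theta z_t\ge1$ on $J$, and hence $\theta\ge c$. Integration then shows that the data differ by $O(\omega)$ in $W^{1,\infty}(J)$ from those of the centered wave $Z=x/\theta$, $w=1/\eps$, $a=1$.

\subsection{Separable flows}

A centered wave can be continued exactly through any entropy profile. The following separation of variables is classical; see \cite{Kel56}.

\begin{lemma}[Separable flows]\label{lem.sep}
Let $a(x)>0$ be given for $x\ge1$, and let
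\begin{align}\label{ode}
  P''=\mu(1+\mu)a^2P^{2\eps-1}, \quad P(1)=1, \quad P'(1)=1+\mu.
\end{align}
Then $p=P\theta^{-1-\mu}$ and $u=\eps^{-1}-\mu^{-1}P'\theta^{-\mu}$ solve \eqref{smooth} and coincide on $x=1$ with the normalized centered wave. Moreover,
\begin{align}\label{sepX}
  \theta Z=\frac{P^{1-\eps}}{a}, \quad
  \theta X_\pm=\frac12\bigg(1\mp\frac{(1-\eps)P'}{aP^\eps}\bigg).
\end{align}
\end{lemma}

\begin{proof}
The equation $u_t+p_x=0$ is immediate. We have $k=aP^\eps\theta^{-\mu}$ and $v=\gamma a^2P^{2\eps-1}\theta^{1-\mu}$. Since $\gamma(1-\mu)=1+\mu$, the equation $v_t=u_x$ is \eqref{ode}. The centered wave corresponds to $a=1$ and $P=x^{1+\mu}$. Finally, \eqref{sepX} follows from $\theta(\log Z)_t=1$ and $\theta u_t/k=-P'/(aP^\eps)$.
\end{proof}

\subsection{Crossing a shock}

A compression wave weakens a shock that it meets head-on, so the entropy behind the shock is one of the unknowns. We prescribe the wave after the crossing and determine the wave before it.

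\begin{proposition}[Crossing a shock]\label{prop.shock}
Let $\mu$ be small, and let $\omega$ be small depending on $\mu$. Let $J$ be normalized and $\omega$-focusing with strength $\lambda\le0.53$. Assume that the state at its lower end is the back state of a right-moving shock with ratio $q_0$, where $2\le\sqrt{\mu q_0}\le10^4$. Then the shock can be continued with constant $w_f$ and $a_f$, and there is a Lipschitz solution to \eqref{smooth} in the triangle bounded by $J$, the shock, and the $(-)$-characteristic $\Gamma$ through the upper end of $J$. Furthermore:
\begin{enumerate}[label=\rm(\roman*)]
\item In the triangle, $x\le6$ and $|\log p|+|X_\pm|\le C$. The function $a$ is decreasing with $a\ge0.465$, and $\sqrt\mu(u_b-u_f)\ge0.3$ along the shock.
\item The front states satisfy $c\le X_-\le C$ and $\sqrt\mu\,|\Delta z_f|/(2k_f)=\lambda+o(1)$.
\item Along $\Gamma$, $\theta$ varies at most by the factor $7$, and $\theta X_+=(a-1)/(2a)+o(1)$.
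\end{enumerate}
\end{proposition}

\begin{proof}
{\em Step 1: The case $\omega=0$.} We look for a separable flow. We parametrize the shock by $\tau=-\sqrt\mu\log\theta$ and write
\begin{align*}
  P'=1+\mu+\mu W, \quad m=\sqrt{\mu q}, \quad U=\sqrt\mu\,k_f\varphi(q).
\end{align*}
Let $\alpha=1/\psi(q_0)$ be the initial value of $k_f$. Since $w_f$ and $a_f$ are constant, we have on the shock
\begin{align*}
  k_f=\alpha\Big(\frac{Pq_0}{q}\Big)^\eps e^{\sqrt\mu\tau}, \quad
  u_f=-\alpha\varphi(q_0)-\frac{k_f-\alpha}{\eps}, \quad
  u_b=\frac{1-e^{\sqrt\mu\tau}}{\eps}-We^{\sqrt\mu\tau}.
\end{align*}
Conditions \eqref{rh} and \eqref{ode} become $\sqrt\mu(u_b-u_f)=U$, $a=\alpha\psi(q)(q_0/q)^\eps$, and
\begin{align*}
  \frac{\dd x}{\dd\tau}=\frac{Pe^{\sqrt\mu\tau}(1-1/q)}{U}, \quad
  \frac{\dd P}{\dd x}=1+\mu+\mu W, \quad
  \frac{\dd W}{\dd x}=(1+\mu)a^2P^{2\eps-1},
\end{align*}
with $(x,P,W)=(1,1,0)$ at $\tau=0$. In terms of $m$, these relations depend smoothly on $\sqrt\mu$ up to $\mu=0$. At $\mu=0$, they read
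\begin{align*}
  U=\alpha m=\sqrt{1-\alpha^2}-(1-\alpha)\tau, \quad
  a=\sqrt{\alpha^2+U^2}, \quad P=x, \quad \frac{\dd x}{\dd\tau}=\frac xU.
\end{align*}
In particular, the first relation can be solved for $m$ when $\mu$ is small. Since $\alpha\le1/\sqrt5$, the limit solution satisfies, for $0\le\tau\le0.6$,
\begin{align*}
  U\ge0.35, \quad x\le5.6, \quad \frac{\dd a}{\dd\tau}<0, \quad a\ge1-\tau.
\end{align*}
For small $\mu$, the solution exists on the same interval and is close to this limit in $C^1$.

At the upper end of $J$, we have $-\sqrt\mu\log\theta=\lambda+o(1)$. Along $\Gamma$, $\dd\log\theta/\dd x=aP^{\eps-1}\le(1+o(1))/x$. Thus, $\theta$ varies at most by the factor $6$, and $\Gamma$ meets the shock at $\tau=\lambda+o(1)$. This proves (i), and (iii) follows from \eqref{sepX}. Finally, $\sqrt\mu\log p_f=(1+\mu)\tau+\sqrt\mu\log(P/q)$ has the $\tau$-derivative $1+o(1)$. Together with \eqref{tang} and $|\dd z_f|=2k_f\,\dd\log p_f$, this gives (ii).

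{\em Step 2: Stability.} We mark the smooth solution of Step 1 by a star and set $V=(u,\log p)$. Given $w_f$ and $a_f$, conditions \eqref{rh} determine $q$ as a smooth function of $V_b$, since
\begin{align*}
  \frac{\pa}{\pa\log q}(u_f+k_f\varphi)=k_f(1+q\varphi'-\eps\varphi)>0
  \quad\mbox{for fixed }p_b.
\end{align*}
Writing the shock as $t=g(x)$, we therefore have to solve \eqref{smooth} for $x\ge1$, $t\ge g(x)$, together with
\begin{align}\label{free}
  g'(x)=\Phi\big(V(x,g(x))\big), \quad a(x)=\Psi\big(V(x,g(x))\big),
\end{align}
where $\Phi$ and $\Psi$ are smooth. Since $g'>1/Z$, both characteristics through a point of the triangle reach $J$ when $x$ decreases.

Let $\mathcal E(x)$ be the supremum of $|V-V^*|+|g-g^*|+\sum_\pm|X_\pm-X_\pm^*|$ over the part of the triangle to the left of $x$. By \eqref{tang} and \eqref{free}, $a'$ is a smooth function of $V$ and $X_\pm$ on the shock. Hence, as long as $\mathcal E$ is small,
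\begin{align}\label{aprime}
  |a-a^*|+|(a-a^*)'|\le C\mathcal E.
\end{align}
We subtract equations \eqref{smooth}, \eqref{ricc}, and the equation for $g$ from their starred versions, and integrate in $x$ along the unstarred characteristics and the shock, respectively. The starred solution has bounded second derivatives, so
\begin{align*}
  \mathcal E(x)\le C\omega+C\int_1^x\mathcal E(y)\,\dd y.
\end{align*}
Gronwall's lemma gives $\mathcal E\le C\omega$. Thus, (i)--(iii) persist for small $\omega$.

{\em Step 3: Existence.} We smooth the data on $J$. In \eqref{free}, we extend the right-hand side of the second equation as a constant to $x<1$ and convolve it with a mollifier supported in $(h,2h)$. On each successive $x$-interval of length $h$, the coefficient $a$ is then known and smooth. We solve the classical Cauchy problem for $V$ and afterwards the differential equation for $g$. Estimate \eqref{aprime} holds with an additional term whose integral is $O(h)$. Hence, $\mathcal E\le C(\omega+h)$, and the approximate solution exists in the whole triangle. The Arzel\`a--Ascoli theorem allows us to pass to the limit.
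\end{proof}

\subsection{Crossing a contact}

\begin{proposition}[Crossing a contact]\label{prop.contact}
Let $J$ lie on a contact with $a^{\rm right}=ra^{\rm left}$, $\frac12\le r\le10^4$, and let $a$ be constant to the right of $J$. Assume that the data on the left side are $\omega$-focusing with strength $\lambda\le1$. If $\omega$ is small depending on $\mu$, the solution exists in the whole triangle of determinacy to the right of $J$, where
\begin{align*}
  -C\le\theta X_+\le0.6, \quad 0.4\le\theta X_-\le C.
\end{align*}
The strength on the right side of $J$ is $\frac{r+1}{2r}\lambda+O(\omega)$.
\end{proposition}

\begin{proof}
We normalize $J$ and use Lemma \ref{lem.sep} with $a=r$. Integration of \eqref{ode} gives
\begin{align*}
  (P')^2=(1+\mu)^2\big(1+r^2(P^{2\eps}-1)\big).
\end{align*}
Thus, $P$ exists for all $x\ge1$, $P'>0$, and $\theta Z\le Cx$. It follows that $\int_1^\infty\dd x/(\theta Z)=\infty$, so the triangle is a compact subset of $\{\theta>0\}$. By \eqref{sepX}, $\theta X_+<\frac12<\theta X_-$. For $\omega>0$, we repeat Step 2 of the previous proof with fixed $a$ and without a shock. The formula for the strength follows from \eqref{trans}, since $k^{\rm right}=rk^{\rm left}$ along $J$.
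\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Merging of shocks}\label{sec.merge}

We now construct the local flow from which the cascade is built. For $M>0$ and an integer $n\ge2$, let
\begin{align*}
  \zeta_M=\sqrt{1+\frac{M^2}{n^2}}, \quad
  m_M=\frac Mn\sum_{i=0}^{n-1}\zeta_M^i.
\end{align*}
Then $\zeta_M^n\to1$ and $m_M\to M$ as $n\to\infty$.

\begin{lemma}[Merging train]\label{lem.merge}
Let $M$ and $n$ be fixed and let $\mu$ be small. In a neighborhood of the origin, there is a piecewise Lipschitz entropy solution with the following structure.
\begin{enumerate}[label=\rm(\roman*)]
\item A {\em train} of $n$ right-moving shocks, each with ratio $q=M^2/(n^2\mu)$, arrives at the origin. A right-moving shock $S$ with constant ratio $q_S$ and a contact leave the origin. In each sector between these curves, $a$ is constant.
\item In the {\em front sector}, ahead of the train and of $S$, we have $a=1$, $w=1/\eps$, and, for some $Z_1>1$,
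\begin{align}\label{front}
  Z=\frac{1+x}{1-t}, \qquad Z=\frac{x}{-t}, \qquad Z=\frac{Z_1+x}{1-t}
\end{align}
before, inside, and after the fan $\{-t\le x\le-Z_1t\}$, respectively.
\item In all other sectors, $c\le X_-\le C$ and $0\le X_+\le C$.
\item Call the sectors to the left and right of the contact {\em cold} and {\em hot}. As $\mu\to0$, their states at the origin satisfy
\begin{align*}
  \sqrt\mu\,u\to m_M, \quad \log p=n\log q, \quad k_{\rm cold}\to\zeta_M^n, \quad
  k_{\rm hot}\to\sqrt{1+m_M^2},
\end{align*}
and $\sqrt{\mu q_S}\to m_M$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Step 1: States at the origin.} Starting from $(u,p,k)=(0,1,1)$, we apply \eqref{rh} $n$ times with the ratio $q$. The final state has $p_n=q^n$, and \eqref{strong} gives $k_n\to\zeta_M^n$ and $\sqrt\mu\,u_n\to m_M$. We want to reach the same values $(u_n,p_n)$ by a left-moving compression wave followed by a single shock. This means that
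\begin{align}\label{match}
  u_n=k_f\varphi(q_S)-\frac{k_f-1}{\eps}, \quad k_f=(p_n/q_S)^\eps, \quad 1<q_S<p_n.
\end{align}
Uniformly in this range, $k_f\to1$ and $\sqrt\mu(k_f-1)/\eps\to0$. The right-hand side of the first equation is negative at $q_S=1$. At $q_S=p_n$, it exceeds $u_n$, because $\mu p_n\to\infty$. Hence, \eqref{match} has a solution, and $\sqrt\mu\,\varphi(q_S)\to m_M$. This proves (iv). We set $Z_1=(p_n/q_S)^{1-\eps}$. The three functions in \eqref{front} solve $Z_t=ZZ_x$ and agree on the edges of the fan, so they define a simple wave.

{\em Step 2: Shocks with constant ratio.} Consider a Lipschitz flow with constant $a$ and $w$ and with $X_-\ge c$. We fix one of the ratios $q$, $q_S$ and define a curve through the origin by $\dd x/\dd t=\sigma$. By \eqref{tang}, $k_f$ has a positive derivative along this curve. The back states \eqref{rh} have constant $a_b$ and
\begin{align*}
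  w_b=w_f+\frac{k_f}{\eps}(\psi-1+\eps\varphi), \quad
  z_b=w_f-\frac{k_f}{\eps}(\psi+1-\eps\varphi).
\end{align*}
Both brackets are positive, since $\psi>1$ and $\eps\varphi\to0$. As $\sigma<Z_b$, we can use the back states as Cauchy data in (L1). Near the origin, the resulting flow behind the shock satisfies $c\le X_\pm\le C$.

{\em Step 3: The sectors.} We apply Step 2 for $t\le0$ to the first flow in \eqref{front}. This gives the first shock and the flow behind it, up to the $(+)$-characteristic that ends at the origin. We continue the flow beyond this characteristic as a simple wave with constant $w$, in which $X_-\ge c$. The second shock is supersonic, so it lies in this simple wave, and Step 2 applies again. In this way, we obtain the whole train. Step 2, applied to the third flow in \eqref{front}, gives $S$ and a smooth flow in the hot sector.

Along $S$, we have $\dd u_b=k_f(\eps\varphi-1)\,\dd\log p_b$ and $\sigma/Z_b\to0$. By \eqref{tang}, the hot flow satisfies $(\log p)_t>0$ and $u_t/(\log p)_t\to-1$ at the origin. Since $k_{\rm cold}\to\zeta_M^n>1$, its trace $(u,p)$ on $x=0$ yields $X_\pm>0$ on the cold side of the contact as well. We define the flow in the cold sector by (L1), with Cauchy data on the last shock of the train and on the contact. These data agree at the origin by \eqref{match}, and (iii) follows from \eqref{lax}.
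\end{proof}

\begin{remark}
Constant states would suffice for the merging itself. We need $X_-\ge c$ because a constant state in an incoming wave stays constant when the wave is traced back, so that the wave would never become $\omega$-focusing.
\end{remark}

We use only $M=3$ and $M=3000$. We fix $n$ so large that
\begin{align}\label{choice}
  \frac{\sqrt{1+m_3^2}}{\zeta_3^n}>3, \quad
  \zeta_{3000}^{2n}\zeta_3^{10n}<2, \quad
  \zeta_{3000}^n\zeta_3^{10n}\,\frac{10m_3+m_{3000}}{2\sqrt{1+m_{3000}^2}}<0.51.
\end{align}
This is possible, since the three expressions converge to $\sqrt{10}$, to $1$, and to a number less than $0.505$. The second inequality implies that $M\le m_M\le2M$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Construction inside the backward cone}\label{sec.cone}

\subsection{Arrangement of the stages}

For $j=0,1,2,\ldots$, {\em stage $j$} is the image under a symmetry of the flow in Lemma \ref{lem.merge}. If $j$ is a multiple of $11$, we take $M=3000$ and call the stage a {\em driver}. Otherwise, we take $M=3$ and call it an {\em amplifier}. Unless stated otherwise, we describe each stage in its own coordinates, those of Lemma \ref{lem.merge}. In these coordinates, the common final time $T$ is $t=\eta$. We introduce
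\begin{align*}
  L_j=\{x=-\delta\eta\}, \quad E_j=\{x=0\}, \quad O_j=(-\delta\eta,-K\eta)\in L_j.
\end{align*}
Only the part of the flow to the right of $L_j$ is used. Thus, the train is launched from $L_j$, and it merges on $E_j$ into the shock $S_j$. The {\em plate} $\Pi_j$ is the part of the cold sector between $L_j$ and $E_j$.

The coordinates of stage $0$ are the physical ones, with initial time $t_0=-K\eta$. Stage $j+1$ is placed as follows:
\begin{itemize}
\item If $j$ is an amplifier, then $L_{j+1}=L_j$ and the orientation is kept. If $j$ is a driver, then $L_{j+1}=E_j$ and the orientation is reversed.
\item The unit of time is multiplied by $\delta^2$.
\item The remaining units and the translation of $u$ are chosen such that the front state of stage $j+1$ at $O_{j+1}$ equals the state of $\Pi_j$ at this point.
\end{itemize}
In the coordinates of stage $j$, the point $O_{j+1}$ has $\theta=K\delta^2\eta$, so it lies on an edge of $\Pi_j$, and stage $j+1$ points into the plate. The units satisfy
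\begin{align}\label{units}
  \frac{\bar p_{j+1}}{\bar p_j}=q^n(1+O(\eta)), \quad
  \frac{\bar k_{j+1}}{\bar k_j}=\psi(q)^n(1+O(\eta)),
\end{align}
where $q$ is the ratio in the train of stage $j$. Hence, a distance $O(\eta)$ in stage $j+1$ is a distance $O(\delta^2\eta)$ in stage $j$, which is much less than the width of $\Pi_j$. The $x$-intervals of the plates are nested and shrink to a point $x_*$.

Let $H_{j+1}$ be the characteristic in $\Pi_j$ that arrives at $O_{j+1}$ from the opposite edge. One of its endpoints lies on $E_j$. Let $G_j$ be the $(-)$-characteristic of the hot sector that arrives at this endpoint. It starts at a point $Q_j\in S_j$, at which $x$ and $\theta$ lie between $c\eta$ and $C\eta$.

From Lemma \ref{lem.merge}, we retain the flow between the shocks of the train, in $\Pi_j$ below $H_{j+1}$, and in the hot sector below $G_j$. We also retain the $(-)$-characteristics of the front sector, from the one through $O_j$ to the one through $Q_j$. Three regions remain to be filled:
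\begin{itemize}
\item the {\em bulk}, which lies above $G_j$ in $0<x<x(Q_j)$;
\item the {\em layer}, which lies behind the continuation of $S_j$ in $x>x(Q_j)$;
\item the {\em front region} $F_j$, which lies above $H_j$ and ahead of the train and of $S_j$. For $j=0$, the line $t=t_0$ replaces $H_j$.
\end{itemize}
For $j\ge1$, the region $F_j$ extends across the plate of stage $j-1$ and ends at a vertical segment $J_j$ on the edge opposite to $L_j$. By the placement rules, $J_1\subset L_0$ and
\begin{align}\label{link}
  J_{j+1}\subset E_j\ \mbox{ if $j$ is an amplifier}, \qquad
  J_{j+12}\subset E_j\ \mbox{ if $j$ is a driver}.
\end{align}
In both cases in \eqref{link}, the two stages have the same orientation.

We choose $K$ as follows. If $S_j$ is continued from $Q_j$ by Proposition \ref{prop.shock}, it stays in $x\le C_0\eta$, where $C_0$ depends only on $n$ and $\mu$. We set $K=2C_0+5$. A curve that starts at $O_j$ with speed at least $\frac12$ is then to the right of $x=(C_0+1)\eta$ for all $t\ge-\eta$.

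\subsection{Tracing back the compression waves}

We define
\begin{align*}
  \Lambda_j=0.54\cdot0.7^{\,i}, \quad\mbox{where }i\in\{0,\ldots,10\}
  \mbox{ and $j+i$ is a multiple of }11.
\end{align*}
Thus, $\Lambda_j=0.7\Lambda_{j+1}$ for an amplifier, while $\Lambda_j=0.54$ and $\Lambda_{j+12}<0.016$ for a driver. From now on, $\omega=\sqrt\eta$ and $\delta\le\eta^2$.

\begin{proposition}[Finite cascade]\label{prop.cone}
Let $\mu$, $\eta$, $\delta$ be sufficiently small. For every $N\ge1$, the stages $0,\ldots,N-1$ can be completed to a piecewise Lipschitz entropy solution in the region $\Omega_N$ bounded by $t=t_0$ and the two backward characteristics from $O_N$. Each segment $J_j$, $1\le j\le N$, is $\omega$-focusing with strength at most $\Lambda_j$. The data at $t=t_0$ have $a=1$ and are bounded and Lipschitz continuous, uniformly in $N$.
\end{proposition}

\begin{proof}
We use downward induction on $j$. The segment $J_N$ is a point, and we regard $J_i$ as empty for $i>N$. Let $j<N$, and assume that all stages with larger index have been completed.

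{\em Step 1: The data on $E_j$.} The flow to the left of $E_j$ is known, and it determines $(u,p)$ on $E_j$ above $G_j$. These data lie in $\theta\le C\delta\eta$ and end with the segment $J$ given by \eqref{link}. We claim that on the hot side, $|\log k|\le C$, both $w$ and $z$ decrease at every jump, and
\begin{align}\label{data}
  0\le\frac{1}{X_-}\le C\delta, \qquad \theta|X_+|\le C\eta\ \mbox{ below }J,
\end{align}
where the second bound holds away from the jumps. We also claim that the total strength $\lambda=\sqrt\mu\,|\Delta z|/(2k_{\rm hot})$ satisfies
\begin{align}\label{budget}
  \lambda\le\tfrac23\Lambda_{j+1}+o(1)\ \mbox{ for an amplifier}, \qquad
  \lambda\le0.526+o(1)\ \mbox{ for a driver}.
\end{align}

For an amplifier, the data consist of $J$ only, and $r>3$ by \eqref{choice}. The claims follow from Proposition \ref{prop.contact}.

For a driver, $E_j=L_{j+1}=\dots=L_{j+11}$. Below $J$, the data are the traces of the stages $j+1,\ldots,j+11$, as far as their indices are less than $N$. These traces join continuously at the points $O_i$. In the coordinates of each of these stages, $\theta\le C\eta$, $0\le X_\pm\le C$, and $X_++X_-\ge c$. On the cold side, $k<2$ by \eqref{choice}, whereas $k>2000$ on the hot side. Hence, \eqref{trans} gives \eqref{data} below $J$. On $J$, we use Proposition \ref{prop.contact}.

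The eleven trains move to the left. At each launch, $u$ decreases by an amount of order $\mu^{-1/2}$, while $k/\eps$ increases on the hot side by an amount of order $\log(1/\mu)$. So $w$ and $z$ decrease for small $\mu$, and $k=k_{\rm hot}(1+o(1))$ on the hot side. By Lemma \ref{lem.merge}(iv) and \eqref{units}, the total decrease of $\sqrt\mu\,z$ below $J$ is at most
\begin{align*}
  \zeta_{3000}^n\zeta_3^{10n}(10m_3+m_{3000})+o(1).
\end{align*}
By \eqref{choice}, this contributes at most $0.51$ to $\lambda$. The segment $J$ contributes at most $\Lambda_{j+12}+o(1)$. This proves \eqref{budget}.

{\em Step 2: The bulk.} We apply (L1) with $z$ given on $E_j$ and $w$ given on $E_j$ and $G_j$. Where the $(+)$-characteristic leaving $E_j$ at time $t_1$ meets the $(-)$-characteristic arriving at time $t_2\ge t_1$, we have $2k/\eps=w(t_1)-z(t_2)$. Since $z$ decreases by a bounded amount, $k(t_1)\le k\le k(t_1)+C$. The same argument applies to the characteristics leaving $G_j$. Thus, $|\log Z|\le C$.

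By \eqref{lax}, $X_-$ stays positive and finite when it is traced backward in time. The bound $\theta X_+\le C\eta$ holds on $G_j$ and on $E_j$ below $J$, and \eqref{lax} preserves it up to a constant factor. The $(+)$-characteristics leaving $J$ remain in the triangle of Proposition \ref{prop.contact} until they leave $\Omega_N$. Negative values of $X_+$ cannot blow up forward in time. Consequently, the solution exists in the whole bulk, with
\begin{align}\label{outgoing}
  \theta X_+\le0.6\ \mbox{ everywhere}, \qquad
  |X_+|\le C\ \mbox{ on the characteristics leaving }G_j.
\end{align}

All $(+)$-characteristics leaving $E_j$ stay in $\theta\le C\delta\eta$, and therefore in $x\le C\delta\eta$. Outside this zone, $w$ varies by $O(\eta)$, so $Z$ is constant along each $(-)$-characteristic up to a factor $1+O(\eta)$. Let $J'$ be the side $x=x(Q_j)$ of the bulk, on which $c\eta\le\theta\le\eta$. We integrate \eqref{lax} from $E_j$ back to $J'$ and use \eqref{data}:
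\begin{align*}
  \frac{1}{X_-}=\theta(1+O(\eta))+O(\delta), \quad \theta X_+=O(\eta)\quad\mbox{on }J'.
\end{align*}
Since $C(\eta+\delta/\eta)\le\omega$, the segment $J'$ is $\omega$-focusing. Its strength is $\lambda+O(\eta)\le0.53$.

{\em Step 3: The layer.} We normalize $J'$ and apply Proposition \ref{prop.shock}. This continues $S_j$ and fills the layer. The new front states have $w=1/\eps$, $a=1$, and $X_-\ge c$.

{\em Step 4: The front region.} From every new point of $S_j$, we draw the straight $(-)$-characteristic backward in time. Since $Z_f$ increases along $S_j$, these lines do not meet each other or the retained ones. Together, they form a simple wave with $\frac12\le Z\le C$. Across the retained part, $\log p$ increases by at most $n\log q+O(\eta)$. By Proposition \ref{prop.shock}(ii), the whole wave satisfies
\begin{align}\label{total}
  \tfrac12\sqrt\mu\,|\Delta z|=\lambda+o(1).
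\end{align}
For $j=0$, this is the flow in $F_0$.

For $j\ge1$, we use the simple wave only behind the $(+)$-characteristic $R_j$ leaving $O_j$. By the choice of $K$, the train and $S_j$ lie behind $R_j$. Between $H_j$ and $R_j$, we solve the Goursat problem with $w$ given on $H_j$ and $z$ given on $R_j$. We estimate the solution in the units of stage $j-1$, keeping the present orientation. The region lies in $\theta\le C\delta\eta$, and $|X_+|\le C$ on $H_j$ by Lemma \ref{lem.merge}(iii). Thus, $w$ varies by $O(\delta\eta)$, $|\log Z|\le C$, and $|X_+|\le C$ throughout. Every $(-)$-characteristic ends at a point with $\theta\le C\delta^2\eta$ and $0\le1/X_-\le C\delta^2$. Hence, the solution exists up to $J_j$, where $\theta\ge c\delta\eta$, and \eqref{lax} gives
\begin{align*}
  \theta X_-=1+O(\delta/\eta), \quad \theta X_+=O(\delta\eta)\quad\mbox{on }J_j.
\end{align*}
So $J_j$ is $\omega$-focusing. By \eqref{total}, its strength is $\lambda+o(1)$. This is at most $\Lambda_j$ by \eqref{budget}, because $\frac23<0.7$ and $0.526<0.54$.

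Steps 1--4 use the induction hypothesis only through the fixed numbers $\omega$ and $\Lambda_i$. Their constants are therefore independent of $j$ and $N$, and the induction closes.

{\em Step 5: The gas to the left of $L_0$.} We give this gas the value $a=1$ and reflect it to the right. The data on $L_0$ consist of the trace of stage $0$, followed by $J_1$, and the ratio $r$ lies in $[\frac12,1]$. We proceed as in Steps 1 and 2, prescribing a constant $w$ on $t=t_0$. The only difference is that $X_-$ may be negative below $J_1$. Away from the jumps, however, $|X_-|\le C$ there, and the total time is $O(\eta)$. So $z$ increases by at most $O(\eta)$, and \eqref{lax} excludes a blow-up.

On both sides of $L_0$, the centers of all fans lie in $t\ge-\eta$. Thus, \eqref{lax} bounds $X_\pm$ at $t=t_0$ uniformly in $N$. The data are continuous at $O_0$, which finishes the proof.
\end{proof}

The bounds in this proof are uniform in $N$, and they include local Lipschitz bounds away from the launching and merging points. By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence of the solutions converges as $N\to\infty$, together with its shocks and boundary characteristics. We obtain a solution in a {\em cone} $\Omega$, bounded by a compact interval of $t=t_0$ and by two characteristics that meet at $(x_*,T)$. We denote both characteristics by $\Gamma$. All estimates above hold in $\Omega$, and the trains lie in its interior.

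%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Continuation outside the cone}\label{sec.out}

We extend the initial data continuously by constants. The shocks $S_j$, the contacts, and the reflected waves leave the cone through $\Gamma$. We have to show that they produce no further singularity before time $T$.

\begin{proposition}[Exterior solution]\label{prop.out}
Let $\mu$, $\eta$, $\delta$ be sufficiently small. The solution in $\Omega$ extends to a piecewise Lipschitz entropy solution on $\R\times[t_0,T)$. Its discontinuities outside $\Omega$ are the shocks $S_j$ and the contacts on $L_0$ and $E_j$. In the front region, the layer, and the bulk of stage $j$, we have $|u|+|\log p|+|\log k|\le C$, and $u_b-u_f\ge c$ along $S_j$.
\end{proposition}

\begin{proof}
Up to any time $T'<T$, only finitely many discontinuities have left the cone. Near $\Gamma$, the continuation provided by (L2) agrees with the solution in $\Omega$ by uniqueness. It is therefore sufficient to prove a priori bounds outside $\Omega$. We proceed by induction on $j$, assuming that
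\begin{align}\label{ahead}
  |X_\pm|\le C\delta^2/\eta\quad\mbox{in }F_j\setminus\Omega.
\end{align}
For $j=0$, the state in this region is constant. The estimates below are closed by a continuity argument in time.

{\em Step 1: The shock.} We use the normalized coordinates of Proposition \ref{prop.shock}. Let $\theta_0\ge c$ be the value of $\theta$ at which $\Gamma$ meets $x=1$, and set
\begin{align*}
  \vartheta=\theta+10^{-3}\theta_0, \quad s=-\log\vartheta, \quad
  A=\vartheta X_-, \quad B=\vartheta X_+.
\end{align*}
In the part of the layer outside $\Omega$, the variable $s$ ranges in an interval of length less than $10$. We assume there that
\begin{align}\label{boot}
  |A|\le0.6, \quad -0.6\le B\le0.38,
\end{align}
and we will improve these bounds.

We differentiate $u_b-u_f=k_f\varphi(q)$ along $S_j$ with respect to $s$. By \eqref{tang} and \eqref{boot}, the derivative of $u_b$ is bounded independently of $\mu$. By \eqref{ahead}, the derivatives of the front state are $O(\delta^2)$. Since $k_f\varphi$ is of order $\mu^{-1/2}$, \eqref{strong} shows that $\dd\log q/\dd s=o(1)$. Using \eqref{tang} again, we find that
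\begin{align}\label{reflect}
  A=-B+o(1)\quad\mbox{on }S_j.
\end{align}
Furthermore, $q$ changes only by a factor $1+o(1)$, and the variation of $\log a$ in the gas shocked outside $\Omega$ is $o(1)$. In the rest of the layer, $a$ is decreasing in $x$, with $0.465\le a\le1$.

{\em Step 2: The layer.} By \eqref{boot}, $z/k_{\rm hot}$ varies on $x=1$ by an amount that is bounded independently of $\mu$. Thus, $|\log Z|\le C$ along the $(+)$-characteristics that cross $\Gamma$ in the bulk. Those that reach $x=1$ come from $G_j$, since the others stay in a zone of relative size $O(\delta)$; see also Step 3. By \eqref{outgoing} and \eqref{lax}, $B=O(\eta)$ on $x=1$.

Along the $(-)$- and $(+)$-characteristics, respectively, equations \eqref{ricc} become
\begin{align*}
  \frac{\dd A}{\dd s}&=A\big(A+(1-2\mu)B-1\big)+\frac{B-A}{2}\,\frac{\dd\log a}{\dd s}, \\
  \frac{\dd(aB)}{\dd s}&=aB\big(B+(1-2\mu)A-1\big)+\frac{A+B}{2}\,\frac{\dd a}{\dd s}.
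\end{align*}
Both brackets are negative by \eqref{boot}. Up to a total error $o(1)$, $a$ decreases along $(+)$-characteristics and increases along $(-)$-characteristics.

As long as $B<0$, we have $\dd(aB)\ge\frac12\dd a$, so $aB-\frac12(a-1)$ does not decrease. This quantity is at least $-0.001$ on $\Gamma$ by Proposition \ref{prop.shock}(iii), and the same holds on $x=1$ and at the zeros of $B$. Therefore,
\begin{align*}
  B\ge\frac{a-1}{2a}-\frac{0.001}{a}-o(1)\ge-0.58.
\end{align*}
By \eqref{reflect}, $|A|\le0.58+o(1)$ on the shock, where all $(-)$-characteristics of the layer start. In the equation for $A$, the first term drives $A$ toward zero and the second one toward $B$. Hence, $|A|\le0.59$. Finally, as long as $B>0$, we have $\dd(aB)\le0.3|\dd a|$, and $B\le o(1)$ on $\Gamma$ and on $x=1$. This gives
\begin{align*}
  B\le0.3\,\frac{1-a}{a}+o(1)\le0.35.
\end{align*}
Thus, \eqref{boot} holds with strict inequalities.

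{\em Step 3: The bulk.} We return to the coordinates of stage $j$. The values of $z$ in the bulk come from the layer. The values of $w$ come from $\Gamma$ or from $E_j$, where they vary by $O(\delta)$ outside $\Omega$, as Step 4 confirms. Thus, $|\log Z|\le C$.

A $(-)$-characteristic enters the bulk with $1/|X_-|\ge\vartheta/0.6$, where $\vartheta\ge\max\{\theta,c\eta\}$. Until it reaches the zone $\theta\le C\delta\eta$, it crosses only $(+)$-characteristics from $G_j$, so $Z$ changes by a factor $1+O(\eta)$. If $Z_0$, $\theta$, $\vartheta$ denote the values at the entry point, \eqref{lax} yields
\begin{align*}
  \frac{Z^\kappa}{|X_-|}\ge Z_0^\kappa\Big(\frac{\vartheta}{0.6}-(1+C\eta)\theta-C\delta\eta\Big)\ge c\eta.
\end{align*}
Hence, $|X_-|\le C/\eta$.

On the $(+)$-characteristics from $G_j$, the bound $|X_+|\le C$ persists. Any other $(+)$-characteristic starts on $\Gamma$ or on $E_j$ with $\theta\le C\delta\eta$ and $\theta X_+\le0.6$; see \eqref{outgoing} and Step 4. Along it, $z$ varies by $O(\delta)$, so $Z$ is constant up to a factor $1+O(\delta)$. By \eqref{lax}, $X_+$ remains bounded up to time $T$.

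{\em Step 4: The contact and the next front region.} To the left of $E_j$ lies $F_i$, where $i=j+1$ or $i=j+12$ as in \eqref{link}. We use the units of stage $i-1$. After $\Gamma$ has crossed $E_j$, the remaining time is $O(\delta\eta)$. The $(+)$-characteristics of $F_i\setminus\Omega$ start on $\Gamma$ with $|X_+|\le C$, and the $(-)$-characteristics arrive from the bulk with $|X_-|\le C/\eta$. Relations \eqref{trans} express the two waves that leave the contact as bounded linear combinations of the two arriving ones.

As long as all these derivatives are $O(1/\eta)$, the invariants $w$ and $z$ vary by $O(\delta)$ in $F_i\setminus\Omega$, and \eqref{lax} changes $X_\pm$ only by factors $1+O(\delta)$. We conclude that $|X_\pm|\le C/\eta$ in $F_i\setminus\Omega$ and on both sides of $E_j$. In particular, $\theta X_+=O(\delta)$ on the hot side, and $w$ varies there by $O(\delta)$, as used in Step 3. In the units of stage $i$, this is \eqref{ahead}. The constant does not grow in the induction, since the bounds \eqref{boot} do not depend on it.

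In the gas beyond $L_0$, the incoming wave is constant outside $\Omega$. Steps 3 and 4 apply to it and give \eqref{ahead} for $j=1$. Finally, $S_j$ stays in $x\le C\eta$, so it does not reach the opposite edge of $\Pi_{j-1}$. Therefore, no discontinuities meet outside $\Omega$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of the main theorem}\label{sec.proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The integer $n$ is fixed by \eqref{choice}. We have imposed finitely many smallness conditions on $\mu$, and they define $\gamma_0$. For $1<\gamma<\gamma_0$, we choose $K$, $\eta$, and $\delta$ as above and take the solution of Proposition \ref{prop.out}, with $t_0$ translated to zero.

Up to any time $T'<T$, it has finitely many shocks, contacts, and centers of fans. Its variation is bounded near these centers, since $w$ and $z$ are transported there from data of bounded variation. So it is a piecewise Lipschitz entropy solution. Statement (i) follows from Proposition \ref{prop.cone}, as $a=1$ means that $pv^\gamma$ is constant.

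We have $\rho=p/(\gamma k^2)$ and $e=\gamma k^2/(\gamma-1)$. For $q>1$,
\begin{align*}
  \psi(q)>1, \quad \frac{q}{\psi(q)^2}=\frac{q+\mu}{\mu q+1}>1.
\end{align*}
By \eqref{units}, if $\eta$ is small, there is $\chi>1$ such that each of the sequences $\bar p_j$, $\bar k_j$, $\bar p_j/\bar k_j^2$ is at least $\chi^j$. In all regions of stage $j$, the physical values of $p$ and $k$ are comparable to $\bar p_j$ and $\bar k_j$, uniformly in $j$. This gives the lower bounds in (ii). The regions of stage $j$ shrink to $(x_*,T)$ as $j\to\infty$, and the solution is bounded in each of them and beyond $L_0$. This completes the proof of (ii).

The shock $S_j$ exists for $0<T-t<\eta\delta^{2j}$. Behind it, $\rho$, $p$, and $e$ are at least $c\chi^j$, and the velocity jumps across it by at least $c\chi^j$. Given $t$ close to $T$, we choose $j$ with $\eta\delta^{2j+2}\le T-t<\eta\delta^{2j}$. This yields (iii) with $\beta=\log\chi/\log(\delta^{-2})$.
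\end{proof}

\begin{remark}[Size of the data and open questions]
The oscillation of $\log p$ in our initial data is of order $(\gamma-1)^{-1/2}$. The data leave every compact set of states as $\gamma\to1$, so there is no conflict with \cite{Liu77,Tem81}. We have not tried to optimize $\gamma_0$, and the value produced by the proof is extremely close to one. The construction requires exact focusing at every stage. It does not decide whether planar implosions are stable, whether they occur for $C^\infty$ data, or whether they occur for every $\gamma>1$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
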